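\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\hl}{\widehat{\lambda}}
\newcommand{\ho}{\widehat{\omega}}
\newcommand{\Do}{\Delta^{\circ}}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}

\begin{document}

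\title[Jarn\'ik's identity and singular weights]{On Jarn\'ik's identity in all dimensions and the weights for which a vector is singular}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $x\in\bR^d$ and a weight $w$, let $\hl_w(x)$ and $\ho_w(x)$ be the weighted uniform exponents of simultaneous and of dual approximation, normalized so that Dirichlet's value is $1$. Let $K(x)$ be the set of weights with $\hl_w(x)=1$. We prove that $\log\hl_w(x)$ is the distance from $K(x)$ to $w$, and that $\log\ho_w(x)$ is the distance from $w$ to $K(x)$, in the Funk metric of the simplex of weights. For $d=2$ and equal weights this gives Jarn\'ik's identity. Similar formulas hold for matrices and for intermediate exponents. Conversely, every closed set containing the boundary of the simplex is $K(x)$ for some totally irrational $x$. This determines, in every dimension, the joint spectrum of the uniform exponents of a linear form over all weights. We also show that every $F_\sigma$ set of weights is exactly the set of weights for which some vector is singular, and that up to $\sigma$-porous sets no other sets occur.
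\end{abstract}

\maketitle

\section{Introduction}

Singular vectors were discovered by Khintchine \cite{Khi} in 1926. We recall the weighted form of his notion. Let $d\geq2$ and let
\[
\Delta=\Delta_d=\{w\in\bR_{\geq0}^d : w_1+\dots+w_d=1\}
\]
be the simplex of weights. We write $\Do$ for the set of weights with positive entries, and $\partial\Delta=\Delta\smallsetminus\Do$. For $w\in\Do$, a vector $x\in\bR^d$ is \textit{$w$-singular} if, whatever $\eps>0$ is given, the system
\[
\max_{1\leq i\leq d}|qx_i-p_i|^{1/w_i}<\eps/Q,\qquad 0<q<Q
\]
can be solved in integers for all large $Q$. A vector is \textit{totally irrational} if it lies on no rational affine hyperplane.

For a fixed weight, the size of the set of $w$-singular vectors is now known: its Hausdorff dimension is $d-1/(1+\max_i w_i)$. This is due to Cheung \cite{C11} and Cheung--Chevallier \cite{CC16} for equal weights, and to Liao--Shi--Solan--Tamam \cite{LSST} for $d=2$. In general the lower bound was proved by Kim and Park \cite{KP} and the upper bound by Yang and Zhu \cite{YZ}. In this article we fix the vector, and ask how its singularity depends on the weight.

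The strength of singularity is measured by two \textit{uniform exponents}. For $w\in\Delta$, let $\hl_w(x)$ be the supremum of those $\gamma>0$ for which
\begin{equation}\label{sim}
|qx_i-p_i|\leq Q^{-\gamma w_i}\quad(1\leq i\leq d),\qquad 0<q\leq Q
\end{equation}
has an integer solution for all large $Q$. For $w\in\Do$, let $\ho_w(x)$ be the supremum of those $\gamma>0$ for which
\[
|a\cdot x-b|\leq Q^{-\gamma},\qquad |a_i|\leq Q^{w_i}\quad(1\leq i\leq d)
\]
has a solution $a\in\bZ^d\smallsetminus\{0\}$, $b\in\bZ$ for all large $Q$. Both exponents are at least $1$ by Minkowski's theorem. We call $x$ \textit{very singular} for $w$ if $\hl_w(x)>1$. For $w=(1/d,\dots,1/d)$ the classical exponents are $\hl=\hl_w/d$ and $\ho=d\,\ho_w$.

In 1938, Jarn\'ik \cite{Jar} proved that every totally irrational $x\in\bR^2$ satisfies
\begin{equation}\label{jarnik}
\hl(x)+\frac1{\ho(x)}=1.
\end{equation}
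For $d\geq3$, German \cite{G12} obtained the inequalities
\begin{equation}\label{german}
\frac{1-1/\ho(x)}{d-1}\leq\hl(x)\leq1-\frac{d-1}{\ho(x)}.
\end{equation}
Schmidt--Summerer \cite{SS} and Marnat \cite{M18} showed that they are optimal, so neither exponent determines the other. The same happens for $d=2$ and unequal weights \cite{M16,G20}. Thus \eqref{jarnik} has appeared to be special to the unweighted plane.

Our first theorem says that an identity does hold in every dimension, once all weights are considered together. Put
\[
K(x)=\{u\in\Delta:\hl_u(x)=1\},
\]
and for $u,w\in\Delta$ put
\[
D(u,w)=\inf\{c>0: u_i\leq cw_i\text{ for all }i\}\in[1,\infty].
\]
The function $\log D$ is the Funk metric of the simplex. It is not symmetric, and it vanishes only when $u=w$.

\begin{thm}\label{mainthm}
For every $x\in\bR^d$ the set $K(x)$ is compact, and for every $w\in\Do$,
\[
\hl_w(x)=\min_{u\in K(x)}D(u,w)\qquad\text{and}\qquad \ho_w(x)=\min_{u\in K(x)}D(w,u).
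\]
\end{thm}

So knowing only \textit{for which} weights $x$ is very singular gives the value of both exponents at every weight. If $x_i$ is irrational, then the $i$-th vertex of $\Delta$ lies in $K(x)$, because an irrational number has uniform exponent $1$. For $x\notin\bQ^d$ and equal weights, Theorem \ref{mainthm} reads
\[
\hl(x)=\min_{u\in K(x)}\max_i u_i,\qquad \frac1{\ho(x)}=\max_{u\in K(x)}\min_i u_i .
\]
When $d=2$ we have $\max_iu_i+\min_iu_i=1$, and \eqref{jarnik} follows. In general $(1-\min_i u_i)/(d-1)\leq\max_iu_i\leq1-(d-1)\min_iu_i$, and \eqref{german} follows.

Our second theorem describes the sets that occur. It also treats singularity itself, that is, the set
\[
W(x)=\{w\in\Do: x\text{ is }w\text{-singular}\}.
\]
Call a pair $(K,F)$ \textit{admissible} if
\begin{itemize}
\item $K$ is closed and $\partial\Delta\subset K\subset\Delta$;
\item $F$ is an $F_\sigma$ set, $\Delta\smallsetminus K\subset F\subset\Do$, and $F\cap K$ is meager in $\Delta$.
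\end{itemize}

\begin{thm}\label{mainthm_2}
Let $d\geq2$.
\begin{enumerate}
\item\label{real} Let $(K,F)$ be admissible and let $U\subset\bR^d$ be nonempty and open. Then there are totally irrational $x\in U$ with
\[
K(x)=K\qquad\text{and}\qquad W(x)=F,
\]
and they form a set of packing dimension at least $d-1$.
\item\label{conv} For every $x\in\bR^d$ there is an admissible pair $(K(x)\cup\partial\Delta,F)$ such that $W(x)\subset F$ and $F\smallsetminus W(x)$ is $\sigma$-porous.
\end{enumerate}
\end{thm}

Porosity is recalled in \S\ref{sec2.3}; a $\sigma$-porous set is null and meager. The condition $\partial\Delta\subset K(x)$ means that no proper subvector of $x$ is very singular for any weight. It is automatic for totally irrational $x\in\bR^2$. It is also harmless for the dual exponents in every dimension, since $D(w,u)=\infty$ for $w\in\Do$ and $u\in\partial\Delta$. We therefore obtain the joint spectrum for any family of weights, finite or infinite.

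\begin{cor}\label{cor_spec}
Let $S\subset\Do$ and let $f:S\to[1,\infty]$ be a function.
\begin{enumerate}
\item There is a totally irrational $x\in\bR^d$ with $\ho_w(x)=f(w)$ for all $w\in S$ if and only if for each $w\in S$ there is $u\in\Delta$ such that
\[
D(w,u)=f(w)\quad\text{and}\quad D(w',u)\geq f(w')\ \text{ for all }w'\in S.
\]
\item Assume that $f(w)\leq1/(1-\min_iw_i)$ on $S$. There is a totally irrational $x\in\bR^d$ with $\hl_w(x)=f(w)$ for all $w\in S$ if and only if for each $w\in S$ there is $u\in\Delta$ such that
\[
D(u,w)=f(w)\quad\text{and}\quad D(u,w')\geq f(w')\ \text{ for all }w'\in S.
\]
For $d=2$ the assumed bound on $f$ is necessary.
\end{enumerate}
\end{cor}

Totally irrational vectors which are singular for all weights were constructed in \cite{KMW,KMWW,DT}. The next corollary prescribes the set of such weights exactly.

\begin{cor}\label{cor_sing}
Let $d\geq2$.
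\begin{enumerate}
\item Every $F_\sigma$ subset of $\Do$ equals $W(x)$ for some totally irrational $x$.
\item If $x$ is singular for a nonmeager set of weights, then it is very singular for a nonempty open set of weights.
\item A vector $x$ is very singular for all $w\in\Do$ if and only if $\ho(x)=\infty$.
\end{enumerate}
\end{cor}

The proofs take place in the space $\cL_N$ of unimodular lattices in $\bR^N$. Let $\lam_1\leq\dots\leq\lam_N$ denote the successive minima. Write $e^y=\diag(e^{y_1},\dots,e^{y_N})$ for $y\in\bR^N$, and $\fa=\fa_N=\{y\in\bR^N:\sum_iy_i=0\}$. To $\Lam\in\cL_N$ we attach the cone
\[
\cC(\Lam)=\Big\{y\in\fa:\limsup_{t\to\infty}\tfrac1t\log\lam_1(e^{ty}\Lam)=0\Big\}
\]
of directions in which $\Lam$ does not diverge at a linear rate. This cone determines the uniform exponents of all orders, for all diagonal flows. Let $\sigma_k(y)$ be the sum of the $k$ smallest coordinates of $y$.

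\begin{thm}\label{mainthm_3}
For $\Lam\in\cL_N$, $v\in\fa$ and $1\leq k<N$,
\[
\limsup_{t\to\infty}\frac1t\sum_{j=1}^k\log\lam_j(e^{tv}\Lam)=\max_{y\in\cC(\Lam)}\sigma_k(v-y).
\]
\end{thm}

For a real $m\times n$ matrix $\Theta$, let
\begin{align*}
\Lam_\Theta&=\{(\Theta q-p,q):p\in\bZ^m,\ q\in\bZ^n\}\in\cL_{m+n},\\
K_\Theta&=\{(u,v)\in\Delta_m\times\Delta_n:(u,-v)\in\cC(\Lam_\Theta)\}.
\end{align*}
For $\alpha\in\Do_m$ and $\beta\in\Do_n$, let $\ho_{\alpha,\beta}(\Theta)$ be the supremum of those $\gamma>0$ for which
\begin{equation}\label{matsys}
|(\Theta q-p)_i|\leq Q^{-\gamma\alpha_i}\quad(1\leq i\leq m),\qquad |q_j|\leq Q^{\beta_j}\quad(1\leq j\leq n)
\end{equation}
has an integer solution with $q\neq0$ for all large $Q$. Theorem \ref{mainthm} will be deduced from the following identity for a matrix and its transpose.

\begin{thm}\label{mainthm_4}
For every $m\times n$ matrix $\Theta$ and all $\alpha\in\Do_m$, $\beta\in\Do_n$,
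\begin{align*}
\ho_{\alpha,\beta}(\Theta)&=\min_{(u,v)\in K_\Theta}D(u,\alpha)D(\beta,v),\\
\ho_{\beta,\alpha}({}^t\Theta)&=\min_{(u,v)\in K_\Theta}D(\alpha,u)D(v,\beta).
\end{align*}
\end{thm}

Theorems \ref{mainthm}, \ref{mainthm_3} and \ref{mainthm_4} come from one observation: up to bounded factors, the successive minima along a full diagonal orbit are determined by its times of return to one fixed compact set (Proposition \ref{distprop}). The tool behind it is a lemma of Davenport \cite{Dav}, familiar from the proof of the Subspace Theorem \cite{Sch}. German \cite{G23} has used that lemma to show that the uniform exponents of lattices are trivial, and he developed a multiparametric geometry of numbers in \cite{G22}. Roy \cite{Roy} recently studied the two-parameter successive minima and the weighted exponents of certain extremal numbers.

For Theorem \ref{mainthm_2} we follow Khintchine's scheme of passing from one rational hyperplane to the next, as in \cite{KMW,KMWW,DT}. The new step is to insert between two hyperplanes a rational point whose orbit returns to a fixed compact set for all weights in a prescribed small ball, and stays in the cusp for the positive weights outside a comparable ball (Proposition \ref{step}).

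Three questions are not settled here. We do not describe the possible sets $K(x)\cap\partial\Delta$ for $d\geq3$, which is the reason for the bound in Corollary \ref{cor_spec}(2). We do not describe the possible sets $K_\Theta$ for $m,n\geq2$. Nor do we determine which $\sigma$-porous sets arise in Theorem \ref{mainthm_2}\eqref{conv}.

\medskip
\textit{Structure of the paper.} Section \ref{sec2} relates successive minima to return times, and proves Theorems \ref{mainthm}, \ref{mainthm_3}, \ref{mainthm_4} and \ref{mainthm_2}\eqref{conv}. Section \ref{sec3} produces the rational points just mentioned. In Section \ref{sec4} we assemble them into a Cantor set, and prove Theorem \ref{mainthm_2}\eqref{real} and the corollaries.

\medskip
\textit{Convention.} Norms, distances, balls and successive minima refer to the supremum norm. Inequalities between vectors are coordinatewise, and a minimum over the empty set is $\infty$. We write $X\ll Y$ if $X\leq CY$ with $C$ depending only on the dimension and on the parameters shown as subscripts. For $s\in\bR^d$ we put $\bar s=(s,-\sum_is_i)\in\fa_{d+1}$.

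\section{Successive minima and return times}\label{sec2}

\subsection{Return times}
Minkowski's second theorem states that every lattice $L\subset\bR^N$ satisfies
\begin{equation}\label{mink}
\cov(L)/N!\leq\lam_1(L)\cdots\lam_N(L)\leq\cov(L).
\end{equation}
For $\Lam\in\cL_N$ this gives $\lam_1(\Lam)\leq1$ and $\lam_N(\Lam)\leq\lam_1(\Lam)^{1-N}$. The dual lattice $\Lam^*$ satisfies $\lam_1(\Lam^*)\lam_N(\Lam)\geq1/N$, so
\begin{equation}\label{dual}
\lam_1(\Lam^*)\gg\lam_1(\Lam)^{N-1}\qquad\text{and}\qquad\lam_1(\Lam)\gg\lam_1(\Lam^*)^{N-1}.
\end{equation}
In particular $\cC(\Lam^*)=-\cC(\Lam)$. The functions $y\mapsto\log\lam_j(e^y\Lam)$ are $1$-Lipschitz, so $\cC(\Lam)$ is a closed cone.

The set of \textit{return times} of $\Lam\in\cL_N$ is
\[
R(\Lam)=\{r\in\fa:\lam_1(e^r\Lam)\geq 2^{-N}/N\}.
\]

\begin{prop}\label{distprop}
Let $\Lam\in\cL_N$ and $b\in\bR^N$.
\begin{enumerate}
\item\label{d1} There are $r\in R(\Lam)$, a permutation $\pi$ and $c\in[0,\log N]$ such that
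\[
b_{\pi(j)}-r_{\pi(j)}=\log\lam_j(e^b\Lam)+c\qquad(1\leq j\leq N).
\]
\item\label{d2} For $1\leq k\leq N$,
\[
\Big|\sum_{j=1}^k\log\lam_j(e^b\Lam)-\sup_{r\in R(\Lam)}\sigma_k(b-r)\Big|\ll1 .
\]
\end{enumerate}
\end{prop}

We need the following case of Davenport's lemma \cite{Dav}, \cite[Chapter IV]{Sch}, and include its short proof.

\begin{lem}\label{davenport}
Let $L\subset\bR^N$ be a lattice. There is a permutation $\pi$ such that the diagonal map $g$ which divides the $\pi(j)$-th coordinate by $\lam_j(L)$, for each $j$, satisfies $\lam_1(gL)\geq2^{-N}$.
\end{lem}

\begin{proof}
Choose independent vectors of $L$ realizing the successive minima, and let $V_k$ be the span of the first $k$ of them. Every $z\in L\smallsetminus V_{k-1}$ has $\|z\|\geq\lam_k(L)$.

Suppose that $\pi(1),\dots,\pi(k-1)$ have been chosen. Some nonzero $f_k\in V_k$ vanishes at these coordinates. Let $\pi(k)$ be the index of a coordinate of $f_k$ of largest modulus, and scale $f_k$ so that this coordinate is $1$. By triangularity, $f_1,\dots,f_k$ is a basis of $V_k$.

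Let $z\in L\cap(V_k\smallsetminus V_{k-1})$. Write $z=\sum_{j\leq k}c_jf_j$ and $M=\max_{j\leq k}|z_{\pi(j)}|$. The $\pi(j)$-th coordinate gives $|c_j|\leq M+\sum_{i<j}|c_i|$, hence $|c_j|\leq2^{j-1}M$. Therefore $\lam_k(L)\leq\|z\|\leq2^NM$, and $\|gz\|\geq M/\lam_k(L)\geq2^{-N}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{distprop}]
Apply Lemma \ref{davenport} to $L=e^b\Lam$. By \eqref{mink} we have $\cov(gL)=e^{Nc}$ with $0\leq c\leq\log N$. The lattice $e^{-c}gL$ is unimodular and has first minimum at least $2^{-N}/N$. It equals $e^r\Lam$, where $r$ is defined by the formula in \eqref{d1}. This proves \eqref{d1}.

For this $r$ we have $\sigma_k(b-r)\geq\sum_{j\leq k}\log\lam_j(e^b\Lam)$, which is one half of \eqref{d2}. For the other half, let $r\in R(\Lam)$ be arbitrary. Take independent $z_1,\dots,z_k\in e^r\Lam$ with $\|e^{b-r}z_j\|=\lam_j(e^b\Lam)$. Minkowski's first theorem, applied to the lattice they generate, gives $\|z_1\wedge\dots\wedge z_k\|\gg1$. The map $e^{b-r}$ acts diagonally on $\bigwedge^k\bR^N$ with least eigenvalue $e^{\sigma_k(b-r)}$. Hence
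\[
\prod_{j\leq k}\lam_j(e^b\Lam)\gg\|e^{b-r}z_1\wedge\dots\wedge e^{b-r}z_k\|\gg e^{\sigma_k(b-r)}.\qedhere
\]
\end{proof}

For a unimodular lattice $|\log\lam_j|\leq N|\log\lam_1|$. So Proposition \ref{distprop}\eqref{d1} and the Lipschitz property give
\begin{equation}\label{height}
1+\dist(y,R(\Lam))\ll1+|\log\lam_1(e^y\Lam)|\ll1+\dist(y,R(\Lam))
\end{equation}
for $y\in\fa$. It follows that
\begin{equation}\label{cone}
\cC(\Lam)=\Big\{\lim_{j\to\infty}r_j/t_j:\ r_j\in R(\Lam),\ t_j\to\infty\Big\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainthm_3}]
If $y=\lim r_j/t_j$ is as in \eqref{cone}, then Proposition \ref{distprop}\eqref{d2} with $b=t_jv$ shows that the upper limit is at least $\sigma_k(v-y)$.

Conversely, let $t_j\to\infty$ realize the upper limit, and let $r_j$ be given by Proposition \ref{distprop}\eqref{d1} for $b=t_jv$. Since $|\log\lam_i(e^{tv}\Lam)|\leq t\|v\|+|\log\lam_i(\Lam)|$, the sequence $r_j/t_j$ is bounded. Any of its limit points $y$ lies in $\cC(\Lam)$, and the upper limit equals $\sigma_k(v-y)$.
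\end{proof}

\subsection{Uniform exponents}

\begin{lem}\label{boxes}
Let $\Lam\in\cL_N$ and $b\in\bR^N$.
\begin{enumerate}
\item\label{b1} If $\lam_1(e^{tb}\Lam)\geq1$ for arbitrarily large $t$, then $y\leq b$ for some $y\in\cC(\Lam)$.
\item\label{b2} If some $y\in\cC(\Lam)$ satisfies $y_i<b_i$ for all $i$, then $\lam_1(e^{tb}\Lam)>1$ for arbitrarily large $t$.
\end{enumerate}
\end{lem}

\begin{proof}
In \eqref{b1}, Proposition \ref{distprop}\eqref{d1} gives $t_j\to\infty$ and $r_j\in R(\Lam)$ with $r_j\leq t_jb$. The set $\{y\in\fa:y\leq b\}$ is compact, so we conclude by \eqref{cone}. Assertion \eqref{b2} follows from the definition of $\cC(\Lam)$ and the inequality $\lam_1(e^{tb}\Lam)\geq e^{t\min_i(b_i-y_i)}\lam_1(e^{ty}\Lam)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm_4}]
The dual of $\Lam_\Theta$ is
\[
\Lam_\Theta^*=\{(a,b-{}^t\Theta a):a\in\bZ^m,\ b\in\bZ^n\}.
\]
The first $m$ standard basis vectors lie in $\Lam_\Theta$, and the last $n$ lie in $\Lam_\Theta^*$. Hence every $y\in\cC(\Lam_\Theta)=-\cC(\Lam_\Theta^*)$ has $y_i\geq0$ for $i\leq m$ and $y_i\leq0$ for $i>m$. So the nonzero elements of $\cC(\Lam_\Theta)$ are exactly the vectors $s(u,-v)$ with $s>0$ and $(u,v)\in K_\Theta$. The set $K_\Theta$ is compact, so the minimum $\mu$ in the first formula is attained if $K_\Theta\neq\varnothing$.

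Let $\gamma>0$ and $b=(\gamma\alpha,-\beta)$. Suppose that \eqref{matsys} has no solution with $q\neq0$ for arbitrarily large $Q=e^t$. For these $t$ we have $\lam_1(e^{tb}\Lam_\Theta)\geq1$, because the nonzero vectors with $q=0$ also have norm at least $1$. By Lemma \ref{boxes}\eqref{b1} there is $y\in\cC(\Lam_\Theta)$ with $y\leq b$. It is nonzero, so $y=s(u,-v)$ with $su\leq\gamma\alpha$ and $\beta\leq sv$. Thus $\mu\leq(\gamma/s)s=\gamma$. This shows that $\ho_{\alpha,\beta}(\Theta)\geq\mu$.

Now let $\gamma>\mu$. Choose $(u,v)\in K_\Theta$ and $s$ with $D(\beta,v)<s<\gamma/D(u,\alpha)$. Then each coordinate of $s(u,-v)$ is smaller than that of $b$. By Lemma \ref{boxes}\eqref{b2}, the system \eqref{matsys} has no nonzero solution for arbitrarily large $Q$. Hence $\ho_{\alpha,\beta}(\Theta)\leq\mu$.

Finally, exchanging the two blocks of coordinates and changing the sign of one of them takes $\Lam_\Theta^*$ to $\Lam_{{}^t\Theta}$. Therefore $K_{{}^t\Theta}=\{(v,u):(u,v)\in K_\Theta\}$, and the second formula is the first one applied to ${}^t\Theta$.
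\end{proof}

We now regard $x\in\bR^d$ as a $d\times1$ matrix.

\begin{lem}\label{Kdyn}
For $x\in\bR^d$ we have $K(x)=\{u\in\Delta:\bar u\in\cC(\Lam_x)\}$.
\end{lem}

\begin{proof}
Suppose that $\hl_u(x)=1$, and let $\gamma>1$. As in the previous proof, $\lam_1(e^{tb}\Lam_x)\geq1$ for $b=(\gamma u,-1)$ and arbitrarily large $t$. So some $y\in\cC(\Lam_x)$ satisfies $y\leq b$. The coordinates of $b-y$ are nonnegative with sum $\gamma-1$. Hence $y\to\bar u$ as $\gamma\to1$, and $\bar u\in\cC(\Lam_x)$.

Suppose next that $\hl_u(x)>\gamma>1$. Let $\eta>0$ be small and $t$ large, and write $\langle\cdot\rangle$ for the distance to $\bZ$. Let $q$ solve \eqref{sim} for the weight $u$ and $Q=e^{(1-(d+1)\eta)t}$. By Dirichlet's theorem there is an integer $1\leq k\leq e^{d\eta t}$ with $\langle kqx_i\rangle\leq e^{-\eta t}$ for all $i$. We have $e^{-t}kq\leq e^{-\eta t}$. If $u_i>0$, then also
\[
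e^{u_it}\langle kqx_i\rangle\leq e^{(u_i+d\eta)t}Q^{-\gamma u_i}\leq e^{-\eta t},
\]
provided $\eta$ is small in terms of $u$ and $\gamma$. Thus $\lam_1(e^{t\bar u}\Lam_x)\leq e^{-\eta t}$ for all large $t$, and $\bar u\notin\cC(\Lam_x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By Lemma \ref{Kdyn}, the set $K(x)$ is compact and $K_x=K(x)\times\{1\}$. Apply Theorem \ref{mainthm_4} with $m=d$, $n=1$ and $\alpha=w$.
\end{proof}

\subsection{Singular weights}\label{sec2.3}
In this subsection $B(u,\rho)$ is an open ball in the affine hyperplane spanned by $\Delta$. A set $E\subset\Delta$ is \textit{porous} if for each $w\in E$ there is $c>0$ such that, for arbitrarily small $\rho$, the ball $B(w,\rho)$ contains a ball of radius $c\rho$ disjoint from $E$. It is \textit{$\sigma$-porous} if it is a countable union of porous sets.

We use Dani's correspondence \cite{Dan} in its weighted form, which is immediate from the definitions: for $w\in\Do$,
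\begin{equation}\label{dani}
w\in W(x)\iff\lam_1(e^{t\bar w}\Lam_x)\to0\quad\text{as }t\to\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainthm_2}\eqref{conv}]
Each $r\in R(\Lam_x)$ with last coordinate at most $-1$ can be written as $r=T_r\bar u_r$, where $T_r\geq1$ and the coordinates of $u_r\in\bR^d$ have sum $1$. For positive integers $m,n$ put
\[
U_{m,n}=\bigcup_{T_r\geq n}B(u_r,m/T_r),\qquad G_m=\bigcap_{n}U_{m,n}.
\]
By \eqref{dani} and \eqref{height}, a weight $w\in\Do$ lies outside $W(x)$ if and only if $\liminf_{t\to\infty}\dist(t\bar w,R(\Lam_x))<\infty$. If $\|t\bar w-r\|<m$, then $|t-T_r|<m$ and $\|w-u_r\|<2m/T_r$. Conversely, $\|w-u_r\|<m/T_r$ implies $\|T_r\bar w-r\|<m$. Therefore
\[
W(x)=\Do\smallsetminus\bigcup_mG_m .
\]

Let $F=\Do\smallsetminus G_1$. This is an $F_\sigma$ set containing $W(x)$. By Lemma \ref{Kdyn} and \eqref{dani}, $W(x)$ contains $\Do\smallsetminus K(x)$. By Lemma \ref{Kdyn} and \eqref{cone}, $K(x)$ lies in the closure of each open set $U_{1,n}$. So $K(x)\smallsetminus U_{1,n}$ is nowhere dense, and $F\cap K(x)$ is meager. Thus $(K(x)\cup\partial\Delta,F)$ is admissible.

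The set $F\smallsetminus W(x)$ is the union of the sets $E_{m,n}=(\Do\cap G_m)\smallsetminus U_{1,n}$. If $w\in E_{m,n}$, then there are $r$ with arbitrarily large $T_r$ and
\[
B(u_r,1/T_r)\subset B(w,(m+1)/T_r).
\]
The smaller ball misses $E_{m,n}$ once $T_r\geq n$. So $E_{m,n}$ is porous.
\end{proof}

\section{Rational points with a prescribed return}\label{sec3}

\subsection{Preliminaries on lattices of prime index}
Let $\mu$ be the invariant probability measure on $\cL_d$. For a prime $\ell$ and $f\in L^2(\mu)$, let $T_\ell f(L_0)$ be the average of $f(\ell^{1/d}L)$ over the lattices $L$ which contain $L_0$ with index $\ell$. We use the spectral gap for these Hecke operators \cite{COU}: for each $d\geq2$ there is $\theta\in(0,1)$ such that
\begin{equation}\label{hecke}
\Big\|T_\ell f-\int f\,d\mu\Big\|_2\ll\ell^{-\theta}\|f\|_2
\end{equation}
for all primes $\ell$ and all $f\in L^2(\mu)$. For $d=2$ this is the classical consequence of any nontrivial bound towards the Ramanujan conjecture.

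\begin{lem}\label{overlattice}
There are $c_1,\kappa\in(0,1)$, depending only on $d$, with the following property. For every lattice $L_0\subset\bR^d$ and every sufficiently large prime $\ell$, some lattice $L$ containing $L_0$ with index $\ell$ satisfies
\[
\lam_1(e^vL)\geq c_1\cov(L)^{1/d}\qquad\text{for all }v\in\fa_d\text{ with }\|v\|\leq\kappa\log\ell .
\]
\end{lem}

\begin{proof}
By scaling we may assume that $L_0\in\cL_d$. Let $L_*\in\cL_d$ be proportional to the image in $\bR^d$ of the ring of integers of a fixed totally real field of degree $d$. The product of the coordinates of a nonzero vector of $L_*$ is bounded away from $0$. So there is $c_0\in(0,1)$ with $\lam_1(e^vL_*)\geq c_0$ for all $v\in\fa_d$.

Put $\eta=\ell^{-\theta/d^2}$, and let $B$ be the $\eta$-neighborhood of $I$ in $\SL_d(\bR)$ for the operator norm. Let $f_0,f_*$ be the indicator functions of $BL_0$ and $BL_*$, and let $\mu_0,\mu_*$ be their integrals. Then $\mu_0,\mu_*\gg_{L_0}\eta^{d^2-1}=\ell^{-\theta}/\eta$. By \eqref{hecke},
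\[
\int (T_\ell f_*)f_0\,d\mu\geq\mu_0\mu_*-O\big(\ell^{-\theta}\sqrt{\mu_0\mu_*}\big)>0
\]
for large $\ell$. Hence there are $g_0,g_*\in B$ and $L\supset L_0$ of index $\ell$ with $\ell^{1/d}g_0L=g_*L_*$. The element $g=g_0^{-1}g_*$ satisfies $\|g-I\|\ll\eta$.

Let $\kappa=\theta/(3d^2)$. For $\|v\|\leq\kappa\log\ell$ we have $\|e^vge^{-v}-I\|\ll\eta\ell^{2\kappa}=\ell^{-\kappa}$. So this norm is at most $1/2$ when $\ell$ is large, and then
\[
\ell^{1/d}\lam_1(e^vL)=\lam_1\big((e^vge^{-v})e^vL_*\big)\geq c_0/2 .\qedhere
\]
\end{proof}

\subsection{Rational points near a hyperplane}
From now on it is convenient to use the dual lattice. For $x\in\bR^d$, $w\in\Delta$ and $t\geq0$, let
\begin{align*}
\delta_x(w,t)&=\lam_1\big((e^{t\bar w}\Lam_x)^*\big)\\
&=\min_{(a,b)\in\bZ^{d+1}\smallsetminus\{0\}}\max\big(e^{-tw_1}|a_1|,\dots,e^{-tw_d}|a_d|,\ e^t|a\cdot x-b|\big).
\end{align*}
This is a continuous function of $(x,w,t)$ with values in $(0,1]$. By \eqref{dual}, Lemma \ref{Kdyn} and \eqref{dani},
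\begin{equation}\label{KW}
\begin{split}
K(x)&=\Big\{w\in\Delta:\limsup_{t\to\infty}\tfrac1t\log\delta_x(w,t)=0\Big\},\\
W(x)&=\Big\{w\in\Do:\lim_{t\to\infty}\delta_x(w,t)=0\Big\}.
\end{split}
\end{equation}
We call a hyperplane $\{x:a\cdot x=b\}$ \textit{oblique} if $(a,b)\in\bZ^{d+1}$ and every $a_i$ is nonzero.

\begin{prop}\label{step}
There are $c>0$ and $C\geq8d$, depending only on $d$, such that the following holds. Let $H=\{x:a\cdot x=b\}$ be an oblique hyperplane and $V\subset\bR^d$ an open set meeting $H$. Let $u\in\Do$ and $\rho>0$ satisfy $C\rho<\min_iu_i$, and let $t_0>0$. Then there are $y\in V\cap\bQ^d$ and $t_*>t_0$ such that, for $w\in\Delta$,
\begin{enumerate}[label=(\roman*)]
\item\label{s1} if $\|w-u\|\leq\rho$, then $\delta_y(w,t_*)\geq c$;
\item\label{s2} if $\|w-u\|\geq C\rho$, then $\delta_y(w,t)\leq\|a\|e^{-\gamma(w,u)t}$ for all $t\geq0$, where
\[
\gamma(w,u)=\min\Big(w_1,\dots,w_d,\frac{\|w-u\|}{4d}\Big).
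\]
\end{enumerate}
\end{prop}

It is essential that $c$ and $C$ do not depend on $H$ and $V$. The point $y$ will be very close to $H$, and its $i$-th coordinate will have denominator about $e^{u_it_*}$. These $d+1$ integer relations give \ref{s2}. For \ref{s1} we arrange that $\bZ^d+\bZ y$, the Farey lattice of \cite{CC16}, is a diagonal image of a lattice from Lemma \ref{overlattice}.

\begin{proof}
Put $A=2/\kappa$ and $C=4dA$. Fix a rational point $x_0\in H\cap V$, and let $M$ be its least common denominator. Fix $\eta\in(0,1)$ such that the closed ball of radius $\eta$ about $x_0$ lies in $V$. The lattice $L_0=\bZ^d+\bZ x_0$ has covolume $1/M$.

Let $\ell>M\|a\|$ be a prime, large in terms of all the data so far, and define $T$ by
\[
\ell=e^{A\rho T}.
\]
Let $L\supset L_0$ be given by Lemma \ref{overlattice}. The group $L/\bZ^d$ has order $M\ell$, so it has an element of order $\ell$. Thus
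\[
L=L_0+\bZ\, z/\ell\qquad\text{for some }z\in\bZ^d\smallsetminus\ell\bZ^d.
\]

\smallskip
\textit{Step 1: the denominators.} Let $X_i=e^{u_iT}\ell^{-1/d}$. Since $u_i>2A\rho$, we have $\ell<X_i<e^T$. We claim that there are distinct primes $q_i\in[X_i,2X_i]$, all congruent to $1$ modulo $M$, whose product $Q$ satisfies
\begin{equation}\label{nonzero}
\sum_{i=1}^da_iz_i\,Q/q_i\not\equiv0\pmod\ell .
\end{equation}
By the prime number theorem for the fixed modulus $M$, there are $\gg_MX_i/T$ candidates for $q_i$. Take $j$ with $\ell\nmid z_j$, and choose first the $q_i$ with $i\neq j$. The sum in \eqref{nonzero} is then an affine function of $q_j$ whose constant term is nonzero modulo $\ell$. So at most one residue class modulo $\ell$ is forbidden for $q_j$. This class has at most $2X_j/\ell$ elements in $[X_j,2X_j]$. As $\ell/T\to\infty$, the claim follows. Note that
\begin{equation}\label{Qsize}
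e^T\leq\ell Q\leq2^de^T .
\end{equation}

\smallskip
\textit{Step 2: the numerators.} The vectors
\[
\xi=\Big(\frac{p_1}{\ell q_1},\dots,\frac{p_d}{\ell q_d}\Big),\qquad p\in\bZ z+\ell\bZ^d,
\]
form a lattice of covolume $1/(\ell Q)$. The symmetric convex set
\[
\{\xi\in\bR^d:\|\xi\|\leq\eta,\ |a\cdot\xi|<1/Q\}
\]
has volume $\gg_{a,\eta}1/Q$. Since $\ell$ is large, Minkowski's theorem gives a nonzero lattice vector $\xi$ in this set. Write $p\equiv\nu z\pmod\ell$, and consider the integer
\[
k=\ell Q\,(a\cdot\xi)=\sum_{i=1}^da_ip_i\,Q/q_i,\qquad|k|<\ell .
\]
Suppose that $\ell\mid\nu$. Then $\ell$ divides every $p_i$, so $k=0$. Reducing modulo $q_i$ gives $q_i\mid p_i$, and hence $\xi\in\bZ^d$. This contradicts $0<\|\xi\|<1$.

So $\ell\nmid\nu$, and $k\neq0$ by \eqref{nonzero}. As $0<|k|<\ell<q_i$, we get $q_i\nmid k$, and therefore $q_i\nmid p_i$ for each $i$. We set
\[
y=x_0+\xi\in V,\qquad t_*=\log(M\ell Q).
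\]
By \eqref{Qsize}, $T\leq t_*\leq T+\log(2^dM)$. In particular $t_*>t_0$ for large $\ell$.

\smallskip
\textit{Step 3: proof of \ref{s1}.} Write $p_i=m_iq_i+n_i\ell$ with $m_i,n_i\in\bZ$. If $\mathbf e_1,\dots,\mathbf e_d$ is the standard basis, then
\[
y=x_0+\frac m\ell+\sum_{i=1}^d\frac{n_i}{q_i}\mathbf e_i .
\]
By Step 2, the summands have the pairwise coprime orders $M,\ell,q_1,\dots,q_d$ in $\bQ^d/\bZ^d$. So $y$ has order $M\ell Q=e^{t_*}$, and
\[
\Gamma:=\bZ^d+\bZ y=\bZ x_0+\bZ\frac m\ell+\sum_{i=1}^d\bZ\frac{\mathbf e_i}{q_i}.
\]
Since $q_i\equiv1\pmod M$ and $q_im_i\equiv\nu z_i\pmod\ell$, it follows that
\[
\diag(q_1,\dots,q_d)\,\Gamma=\bZ^d+\bZ x_0+\bZ\,\nu z/\ell=L .
\]

Let $\|w-u\|\leq\rho$. Then $e^{t_*w}\Gamma=(M\ell)^{1/d}e^vL$, where
\[
v_i=t_*w_i-\log q_i-\tfrac1d\log(M\ell)=T(w_i-u_i)+O_M(1).
\]
We have $v\in\fa_d$, and $\|v\|\leq2\rho T=\kappa\log\ell$ when $\ell$ is large. As $\cov(L)=1/(M\ell)$, Lemma \ref{overlattice} gives $\lam_1(e^{t_*w}\Gamma)\geq c_1$.

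A nonzero vector of $e^{t_*\bar w}\Lam_y$ has the form $(e^{t_*w}(qy-p'),e^{-t_*}q)$ with $(p',q)\in\bZ^{d+1}$. If $qy\neq p'$, its norm is at least $c_1$. If $qy=p'$, then $q$ is a nonzero multiple of $e^{t_*}$, and its norm is at least $1$. Hence $\lam_1(e^{t_*\bar w}\Lam_y)\geq c_1$, and \ref{s1} follows from \eqref{dual}.

\smallskip
\textit{Step 4: proof of \ref{s2}.} Let $\|w-u\|\geq C\rho$ and put $\eps=\|w-u\|/(4d)$. Then $A\rho\leq\eps\leq1/8$, so $\ell\leq e^{\eps T}$.

Suppose first that $t\leq(1-2\eps)T$. By \eqref{Qsize},
\[
e^t|a\cdot y-b|=e^t|a\cdot\xi|\leq\ell e^{t-T}\leq e^{-\eps T}\leq e^{-\eps t}.
\]
Thus the pair $(a,b)$ shows that $\delta_y(w,t)\leq\|a\|e^{-\gamma(w,u)t}$.

Suppose now that $t\geq(1-2\eps)T$. The coordinates of $w-u$ have sum zero, so $w_i\geq u_i+4\eps$ for some $i$. The integer $N_i=M\ell q_i$ satisfies $N_iy_i\in\bZ$, and for large $\ell$,
\[
N_i\leq2M\ell^{1-1/d}e^{u_iT}\leq\ell e^{u_iT}\leq e^{(u_i+\eps)T}.
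\]
On the other hand,
\[
(w_i-\eps)t\geq(w_i-\eps)(1-2\eps)T\geq(w_i-3\eps)T\geq(u_i+\eps)T .
\]
Thus the pair $(N_i\mathbf e_i,N_iy_i)$ shows that $\delta_y(w,t)\leq N_ie^{-w_it}\leq e^{-\eps t}$.
\end{proof}

\section{Realization}\label{sec4}

Throughout this section $c$ and $C$ are the constants of Proposition \ref{step}.

\subsection{Construction of a Cantor set}
Fix an admissible pair $(K,F)$ and a nonempty open set $U\subset\bR^d$. We first encode $(K,F)$ by a sequence of balls.

\begin{lem}\label{balls}
There are $u_n\in\Do$ and $\rho_n>0$ $(n\geq1)$ such that $\rho_n\to0$, every coordinate of $u_n$ exceeds $C\rho_n$, and
\begin{enumerate}
\item\label{B1} $K$ is the set of limits of convergent subsequences of $(u_n)$;
\item\label{B2} if $w\in\Do\smallsetminus F$, then $\|w-u_n\|\leq\rho_n$ for infinitely many $n$;
\item\label{B3} if $w\in F$, then $\|w-u_n\|\geq C\rho_n$ for all large $n$.
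\end{enumerate}
\end{lem}

\begin{proof}
The set $(F\cap K)\cup\partial\Delta$ is a meager $F_\sigma$ subset of $K$. So it is the union of an increasing sequence of compact nowhere dense sets $E_k$ $(k\geq1)$ with $\partial\Delta\subset E_k\subset K$. For $k\geq1$ and $j\geq0$ put
\begin{align*}
Y_k&=\{w\in\Delta\smallsetminus E_k:\dist(w,K)\leq1/k\},\\
Y_{k,j}&=\{w\in Y_k:2^{-j-1}\leq\dist(w,E_k)\leq2^{-j}\}.
\end{align*}
The sets $Y_{k,j}$ are compact and their union over $j$ is $Y_k$. The closure of $Y_k$ contains $K$, because $E_k$ is nowhere dense.

Cover each $Y_{k,j}$ by finitely many balls of radius $2^{-j-k-1}/C$ with centers in $Y_{k,j}$. List all these balls in one sequence, with centers $u_n$ and radii $\rho_n$. Along this sequence $j+k\to\infty$, so $\rho_n\to0$. We have $C\rho_n<2^{-j-1}\leq\dist(u_n,\partial\Delta)$, and this distance is the least coordinate of $u_n$.

Since $\dist(u_n,K)\leq\min(1/k,2^{-j})\to0$, all limit points of $(u_n)$ lie in $K$. Conversely, for each $k$, every point of $K$ is within $2^{-k}$ of a center chosen for $Y_k$. This proves \eqref{B1}. A point of $\Do\smallsetminus F$ lies in $K$ and in no $E_k$. So it lies in every $Y_k$, which proves \eqref{B2}.

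For $w\notin K$, assertion \eqref{B3} follows from \eqref{B1} and $\rho_n\to0$. Let $w\in F\cap K$. If $\|w-u_n\|<C\rho_n$ and the $n$-th ball was chosen for $Y_{k,j}$, then
\[
2^{-j-2}\leq\dist(w,E_k)\leq2^{-j+1}.
\]
As $w\in E_k$ for all large $k$, only finitely many pairs $(k,j)$ satisfy these inequalities. This proves \eqref{B3}.
\end{proof}

As in \cite{LSST,KP}, the Cantor set is described by a rooted tree $\cT$. Let $\cT_n$ be the set of vertices of height $n$, and let $P_1,P_2,\dots$ list the rational affine hyperplanes of $\bR^d$. Each vertex $\tau\in\cT_{n-1}$ will carry
\begin{itemize}
\item an oblique hyperplane $H_\tau=\{x:a_\tau\cdot x=b_\tau\}$;
\item a closed ball $\beta(\tau)$ of positive radius, centered on $H_\tau$;
\item a time $t_\tau$ such that
\begin{equation}\label{time}
\rho_nt_\tau\geq n+\log(2\|a_\tau\|).
\end{equation}
\end{itemize}
For the root, take a ball in $U$ with rational center, an oblique hyperplane through this center, and a sufficiently large time.

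Let $\tau\in\cT_{n-1}$ be given. Since $H_\tau$ has dimension $d-1$, for some $\eps_\tau\in(0,1/n)$ there is a finite family of at least $\eps_\tau^{-(d-1-1/n)}$ open balls $V\subset\beta(\tau)$, centered on $H_\tau$, at mutual distances at least $\eps_\tau$. Each $V$ gives one son $\tau'$ of $\tau$, as follows.
\begin{enumerate}[label=(\alph*)]
\item Apply Proposition \ref{step} to $H_\tau$, $V$, $u_n$, $\rho_n$ and $t_0=t_\tau$. This gives a rational point $y\in V$ and a time $t_*>t_\tau$.
\item Choose an oblique hyperplane $H_{\tau'}\neq P_n$ through $y$. Then choose $t_{\tau'}>t_*$ so that \eqref{time} holds for $\tau'$, with $n+1$ in place of $n$.
\item By continuity and compactness, choose an open neighborhood $V'\subset V$ of $y$ such that
\[
\tfrac12\leq\delta_x(w,t)/\delta_y(w,t)\leq2\qquad(x\in V',\ w\in\Delta,\ 0\leq t\leq t_{\tau'}).
\]
\item Choose a closed ball $\beta(\tau')\subset V'\smallsetminus P_n$ of radius less than $1/n$, centered on $H_{\tau'}$. This is possible because $H_{\tau'}\cap P_n$ is nowhere dense in $H_{\tau'}$.
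\end{enumerate}
We obtain the nonempty compact set
\[
\cF=\bigcap_{n\geq0}\ \bigcup_{\tau\in\cT_n}\beta(\tau)\subset U .
\]
By (d), all of its points are totally irrational.

\subsection{The calculation of $K(x)$ and $W(x)$}

\begin{prop}\label{calc}
Every $x\in\cF$ satisfies $K(x)=K$ and $W(x)=F$.
\end{prop}

\begin{proof}
Let $\tau_0,\tau_1,\dots$ be the branch of $\cT$ with $x\in\beta(\tau_n)$ for all $n$, and write $t_n=t_{\tau_n}$. These times increase to infinity by \eqref{time}. By (c) and Proposition \ref{step}\ref{s1}, there are times $t_n^*\in(t_{n-1},t_n)$ such that
\begin{equation}\label{up}
\delta_x(w,t_n^*)\geq c/2\qquad\text{if }\|w-u_n\|\leq\rho_n .
\end{equation}

Let $w\in F$. For all large $n$ we have $\|w-u_n\|\geq C\rho_n$ by Lemma \ref{balls}\eqref{B3}, and also $\min_iw_i\geq2\rho_n$. Since $C\geq8d$, this gives $\gamma(w,u_n)\geq2\rho_n$. For such $n$ and $t\in[t_{n-1},t_n]$, it follows from (c), Proposition \ref{step}\ref{s2} and \eqref{time} that
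\begin{equation}\label{down}
\delta_x(w,t)\leq2\|a_{\tau_{n-1}}\|e^{-\gamma(w,u_n)t}\leq e^{-\gamma(w,u_n)t/2}\leq e^{-n}.
\end{equation}
So $w\in W(x)$ by \eqref{KW}. If instead $w\in\Do\smallsetminus F$, then $w\notin W(x)$ by \eqref{up} and Lemma \ref{balls}\eqref{B2}. Hence $W(x)=F$.

Let $w\in\Delta\smallsetminus K$. Then $w\in F$, and $\liminf_n\gamma(w,u_n)>0$ by Lemma \ref{balls}\eqref{B1}. So \eqref{down} shows that $\delta_x(w,t)$ decays exponentially, and $w\notin K(x)$ by \eqref{KW}.

Finally let $w\in K$, and take a subsequence with $u_n\to w$. Along it, \eqref{up} gives
\[
\delta_x(w,t_n^*)\geq e^{-\|w-u_n\|t_n^*}\,\delta_x(u_n,t_n^*)\geq\tfrac c2\,e^{-o(t_n^*)}.
\]
So $w\in K(x)$ by \eqref{KW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm_2}\eqref{real}]
By Proposition \ref{calc}, it remains to bound the packing dimension of $\cF$. Every ball $\beta(\tau)$ meets $\cF$. So for $\tau\in\cT_{n-1}$, the set $\cF\cap\beta(\tau)$ contains at least $\eps_\tau^{-(d-1-1/n)}$ points at mutual distances at least $\eps_\tau$, where $\eps_\tau<1/n$. A nonempty relatively open subset of $\cF$ contains such sets with $n$ arbitrarily large. Hence it has upper box dimension at least $d-1$.

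By Baire's theorem, in any countable cover of $\cF$ by bounded sets, the closure of some member contains a nonempty relatively open subset of $\cF$. That member has upper box dimension at least $d-1$. Packing dimension equals modified upper box dimension \cite[Chapter 3]{Fal}, so the packing dimension of $\cF$ is at least $d-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_spec}]
In both parts, necessity follows by taking $u\in K(x)$ at which the minimum in Theorem \ref{mainthm} is attained.

For sufficiency in (1), let
\[
K=\{u\in\Delta:D(w',u)\geq f(w')\text{ for all }w'\in S\}.
\]
This set is closed and contains $\partial\Delta$. By hypothesis, $\min_{u\in K}D(w,u)=f(w)$ for each $w\in S$. Apply Theorem \ref{mainthm_2}\eqref{real} to the admissible pair $(K,\Delta\smallsetminus K)$, and then Theorem \ref{mainthm}.

For (2), argue in the same way with $D(u,w')$ in place of $D(w',u)$. We only need to check that $\partial\Delta\subset K$. If $u_j=0$, then $1=\sum_{i\neq j}u_i\leq D(u,w')(1-w_j')$. Hence $D(u,w')\geq1/(1-\min_iw_i')\geq f(w')$.

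If $x\in\bR^2$ is totally irrational, then both vertices lie in $K(x)$. Theorem \ref{mainthm} then gives $\hl_w(x)\leq1/\max_iw_i=1/(1-\min_iw_i)$, which is the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_sing}]
Let $F\subset\Do$ be an $F_\sigma$ set, and let $K$ be the complement in $\Delta$ of the interior of $F$. Then $F\cap K$ is an $F_\sigma$ set with empty interior, so it is meager. Thus $(K,F)$ is admissible, and (1) follows from Theorem \ref{mainthm_2}\eqref{real}.

By Theorem \ref{mainthm_2}\eqref{conv}, the set $W(x)\cap K(x)$ is meager. If $W(x)$ is not meager, then the open set $\Do\smallsetminus K(x)$ is nonempty, which is (2).

By Theorem \ref{mainthm}, $\ho(x)=\infty$ if and only if $K(x)\subset\partial\Delta$. This is (3).
\end{proof}

\begin{rem}
The bound $d-1$ in Theorem \ref{mainthm_2}\eqref{real} is attained for $K=\partial\Delta$. In that case $\ho(x)=\infty$. So, for any $\gamma$ and all large $Q$, such a point $x$ in a fixed ball is within $Q^{-\gamma}$ of one of $O(Q^{d+1})$ hyperplanes. The packing dimension is therefore at most $d-1+(d+1)/\gamma$ for every $\gamma>0$.
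\end{rem}

\end{document}
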